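# Gap heights in the Kohmoto butterfly, monotonicity of the spectral dimension, and Bellissard's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bellissard's conjecture that, at every coupling, the Hausdorff dimension of the Sturmian spectrum is almost surely independent of the frequency. We also prove that this dimension is a continuous nonincreasing function of the coupling for every irrational frequency, and strictly decreasing for the Fibonacci Hamiltonian. Both results follow from new inequalities for the maximum of the Lyapunov exponent in a gap. In particular, these maxima are strictly ordered by the Band–Beckus index.

## 1. Results

For $\alpha\in\mathbb R$ and $\lambda\ge0$, consider the operator on $\ell^2(\mathbb Z)$
$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda v_n\psi_n,\qquad v_n=\lfloor (n+1)\alpha\rfloor-\lfloor n\alpha\rfloor .$$
For $0<\alpha<1$ this is the Kohmoto model. Adding an integer to $\alpha$ only shifts the energy. Let $\Sigma=\Sigma_{\alpha,\lambda}$ be the spectrum, $\nu$ the density of states measure, $N$ its distribution function, and $L(z)=\int\log|z-E|\,d\nu(E)$ the Lyapunov exponent. Writing $\dim$ for Hausdorff dimension, put
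$$D(\alpha,\lambda)=\dim\Sigma,\qquad d(\alpha,\lambda)=\inf\{\dim Y:\nu(Y)=1\}.$$
For irrational $\alpha=[0;a_1,a_2,\dots]$, let $p_n/q_n$ be the convergents and $K_*(\alpha)=\liminf(a_1\cdots a_n)^{1/n}$.

### Previous results

- Bellissard conjectured in the 1980s that for every $\lambda>0$ the function $D(\cdot,\lambda)$ is almost everywhere constant. Damanik and Gorodetski [DG] proved this for $\lambda\ge24$. Cao and Qu [CQ] refined their result and treated $d$, also for $\lambda\ge24$.
- For $\lambda\geq24$, one has $D>0$, and $D<1$ if and only if $K_*<\infty$ [LW, LQW].
- Luna [Lu] proved that $D\to1$ as $\lambda\to0$ when $\alpha$ has bounded type.
- For the Fibonacci frequency, $D$ and $d$ are analytic in $\lambda>0$, with limits $1$ at $0$ and $0$ at $\infty$. See [C, DGY] and the summary in [CQ, Theorem A]. Monotonicity in $\lambda$ was open even in this case: see [DEG, Problem 8.1] and [Y, Conjecture 4.3].
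- Band, Beckus and Loewy [BBL] proved that all gaps are open at every nonzero coupling. Band and Beckus [BB] assigned indices to the gaps of the periodic operators. They observed that gaps become smaller as the absolute value of the index grows, with the negative index dominant, and noted that this awaits a rigorous explanation.

### New results

**Theorem 1 (Bellissard's conjecture).** For every irrational $\alpha\in(0,1)$ and every $\lambda>0$, the numbers $D(\alpha,\lambda)$ and $d(\alpha,\lambda)$ depend only on $\lambda$ and the tail of the continued fraction of $\alpha$. There is a single set of frequencies of full measure on which both are independent of $\alpha$ for all $\lambda>0$.

Put
$$C(\lambda)=\frac{4}{\lambda\,\bigl(1-(1+\lambda^2/8)^{-1/4}\bigr)},\qquad K(\lambda,\lambda')=\exp\int_\lambda^{\lambda'}C .$$

**Theorem 2 (monotonicity).** For every irrational $\alpha$ and $0<\lambda<\lambda'$,
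$$D(\alpha,\lambda')\le D(\alpha,\lambda)\le K(\lambda,\lambda')\,D(\alpha,\lambda').$$
The same holds for $d$. For the Fibonacci Hamiltonian, both dimensions are strictly decreasing.

**Theorem 3.** Let $\alpha\in(0,1)$ be irrational.

1. $D(\alpha,\lambda)\to1$ as $\lambda\to0$.
2. For every $\lambda>0$ we have $D(\alpha,\lambda)>0$, and $D(\alpha,\lambda)<1$ if and only if $K_*(\alpha)<\infty$.

A *label* is an integer $k\neq0$. When $\alpha=p/q$ in lowest terms we also require $-q/2\le k<q/2$, as in [BB]. The *height* of the gap with label $k$ is
$$h_k(\alpha,\lambda)=\max\{L(E):N(E)=\{k\alpha\}\}.$$

**Theorem 4 (gap heights).** Let $\gamma=p/q\in(0,1)$ and $\lambda>0$.

1. $0<\partial_\lambda h_k\le C(\lambda)h_k$ and $\sinh(qh_k)\ge\lambda/2$. The length of every band is strictly decreasing in $\lambda$.
2. The $q-1$ heights satisfy $h_{-1}>h_1>h_{-2}>h_2>\cdots$.
3. If $k$ is a label for $\gamma$ and $m$ is a label for $1/\gamma$, then
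$$|m|\le\gamma|k|-6\ \Longrightarrow\ h_k(\gamma,\lambda)\le\gamma\,h_m(1/\gamma,\lambda),$$
$$|m|\ge\gamma|k|+6\ \Longrightarrow\ h_k(\gamma,\lambda)\ge\gamma\,h_m(1/\gamma,\lambda).$$

Part 2 proves the observation of [BB] when size is measured by height. It also makes their coloring intrinsic: the index of a gap is determined by its rank. Widths are not ordered in this way. To first order in $\lambda$ they are proportional to $|\sin(\pi k\gamma)/\sin(\pi k/q)|$, which for $\gamma=4/9$ is larger at $k=3$ than at $k=2$.

The main idea is to exchange the roles of two curves in the character variety of the one-holed torus. One gives the discriminant, and the other defines the line of energies. This yields Theorem 4. Conformal maps onto comb domains then turn inequalities for heights into inequalities for dimensions.

### Standard facts

The Lyapunov exponent vanishes on $\Sigma$. For irrational $\alpha$ and $\lambda>0$, the spectrum is a Cantor set and
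$$\Sigma_{\alpha,\lambda}\subset\Sigma_{p_{n-1}/q_{n-1},\lambda}\cup\Sigma_{p_n/q_n,\lambda}\tag{1}$$
[BIST]. Every bounded gap has a label [BBG]. The measure $\nu$ is weakly continuous in $\alpha\in\mathbb R$, by dominated convergence applied to its moments, written as phase averages.

For $\gamma=p/q$, let $\Delta_\gamma(E,\lambda)$ be the discriminant. It is monic of degree $q$ in $E$, and it maps each of the $q$ bands monotonically onto $[-2,2]$. Each of the $q-1$ closed bounded gaps contains exactly one critical point, which is a nondegenerate local maximum of $|\Delta_\gamma|$. The maximum value is
$$M_k=2\cosh(qh_k).$$

## 2. Trace polynomials

Identify a slope $p/q\in\mathbb Q\cup\{\infty\}$ with the primitive vectors $\pm(q,p)$. Put $i(p/q,p'/q')=|pq'-p'q|$, and call two slopes *neighbors* if $i=1$.

For $A,U\in SL_2$, set $W_\infty=U$. For $r=p/q$, set
$$W_r=U^{v_{q-1}}A\cdots U^{v_0}A,$$
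with $v_n$ computed at frequency $r$. The trace of $W_r$ is a polynomial $t_r$ in $(x,y,z)=(\operatorname{tr}A,\operatorname{tr}UA,\operatorname{tr}U)$. Let
$$I=x^2+y^2+z^2-xyz-4=\operatorname{tr}[A,U]-2 .$$
We use the following classical facts; see [Bo, G].

- Each $W_r$ belongs to a basis of the free group on $A,U$. For neighbors $a,b$ we have $t_{a+b}+t_{a-b}=t_at_b$, where $a\pm b$ are sums of vectors.
- If $a,b,e$ are pairwise neighbors, then $(t_a,t_b,t_e)$ is a polynomial automorphism of $\mathbb R^3$ preserving $I$. We call it a system of *Farey coordinates*. If $g\in PGL_2(\mathbb Z)$ sends $(a,b,e)$ to $(0,1,\infty)$, then $t_r=t_{g(r)}(t_a,t_b,t_e)$.
- The four *sign changes* $(A,U)\mapsto(\pm A,\pm U)$ preserve every $|t_r|$. In any Farey coordinates, they are the maps that negate an even number of coordinates.

For $\lambda>0$ put $S_\lambda=\{I=\lambda^2\}$ and $\Lambda=\sqrt{4+\lambda^2}$. Taking $A=\begin{pmatrix}E&-1\\1&0\end{pmatrix}$ and $U=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix}$ gives
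$$\Delta_r(E,\lambda)=t_r(E,E-\lambda,2),\qquad (E,E-\lambda,2)\in S_\lambda .$$

Part (b) of the next lemma is the usual escape criterion for trace maps.

**Lemma 5.** Let $a,b$ be neighbors, and fix a point of $S_\lambda$.

(a) If $t_a=t_b=0$, then no $t_r$ equals $\pm2$.

(b) If $|t_a|,|t_b|>2$ and $|t_{a-b}|\le|t_at_b|/2$, then $|t_{ma+nb}|>2$ for all coprime $m,n\ge0$.

*Proof.* (a) The recursion preserves the set of permutations of $(0,0,\pm\Lambda)$.

(b) We have $|t_{a+b}|\ge|t_at_b|/2>\max(|t_a|,|t_b|)$. So the hypothesis passes to the pairs $(a,a+b)$ and $(a+b,b)$, and induction applies. ∎

Let $(u,v,w)$ be Farey coordinates with $w=t_e$. At a point of $S_\lambda$ where
$$Q:=\Lambda^2-w^2=u^2+v^2-uvw$$
is positive, define the vectors
$$X_\pm=Q^{-1}\bigl(\lambda u\pm(2v-uw),\ \lambda v\pm(vw-2u),\ 0\bigr).$$
Substitution gives $dI(X_\pm)=2\lambda$, that is, $d\sqrt I(X_\pm)=1$.

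**Lemma 6.** Let $P\in S_\lambda$ and $r\ne e$.

(a) If $|t_r(P)|\le2$, then $dt_r$ and $dt_e$ are linearly independent at $P$.

(b) If $|t_r(P)|\le2$ and $Q>0$, then $dt_r(X_+)\,dt_r(X_-)\le0$.

(c) If $Q>0$, then $\tau\mapsto\operatorname{arccosh}(|t_r(P+\tau X_\pm)|/2)$ is concave on every interval on which $|t_r|>2$.

*Proof.* Changing Farey coordinates, we may assume $e=\infty$ and $(u,v,w)=(x,y,z)$. Put $\omega=uv/2-w$. The equation $I=\lambda^2$ says that the matrix on the left below is singular, so it has a real factorization
$$\begin{pmatrix}u^2/4-1&(\omega+\lambda)/2\\(\omega-\lambda)/2&v^2/4-1\end{pmatrix}=\begin{pmatrix}a_1\\b_1\end{pmatrix}\begin{pmatrix}a_2&b_2\end{pmatrix}.$$
Then $P$ is realized in $SL_2(\mathbb R)$ by
$$A=\begin{pmatrix}u/2&a_1\\a_2&u/2\end{pmatrix},\qquad UA=\begin{pmatrix}v/2&b_1\\b_2&v/2\end{pmatrix}.$$

Keep $U$ fixed and replace $A$ by $A(1+\tau e_{21})$ or by $A(1+\tau e_{12})$, where $e_{ij}$ are matrix units. This moves $P$ to $P+\tau n_1$ or $P+\tau n_2$ respectively, where $n_i=(a_i,b_i,0)$. With $c_i=2(ub_i-va_i)$, the factorization gives
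$$QX_+=c_2n_1,\qquad QX_-=-c_1n_2,\qquad c_1c_2=-4Q .$$
Thus, when $Q>0$, the vectors $X_+,X_-$ are multiples of $n_1,n_2$ by nonzero factors of the same sign.

The word $W_r$ contains $A$ only with positive exponents. Hence
$$dt_r(n_1)=\sum_j(W^{(j)})_{12},\qquad dt_r(n_2)=\sum_j(W^{(j)})_{21},$$
where the $W^{(j)}$ are cyclic rearrangements of $W_r$. They are conjugate to $W_r$ in $SL_2(\mathbb R)$. Also $W_r\ne\pm1$, since otherwise $A$ and $U$ would commute and $I$ would vanish.

For $W=W_r$, consider the nonzero quadratic form
$$\det(\xi,W\xi)=W_{21}\xi_1^2+(W_{22}-W_{11})\xi_1\xi_2-W_{12}\xi_2^2 .$$
Its discriminant is $t_r^2-4$. If $|t_r|\le2$ it is therefore semidefinite, and its sign $\sigma$ is invariant under conjugation in $SL_2(\mathbb R)$. So $\sigma(W^{(j)})_{21}\ge0\ge\sigma(W^{(j)})_{12}$ for every $j$, and the two entries do not both vanish. Since $dt_e(n_i)=0$, this proves (a) and (b).

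For (c), suppose $f(\tau)=t_r(P+\tau n_i)$ lies in $[-2,2]$ for some nonreal $\tau$. Then $W_r$ has an eigenvector $\xi$ with unimodular eigenvalue. Follow $\operatorname{Im}(\xi_1\bar\xi_2)$ as the factors of $W_r$ are applied. Real factors preserve it. A factor $1+\tau e_{12}$ adds $|\xi_2|^2\operatorname{Im}\tau$, and a factor $1+\tau e_{21}$ adds $-|\xi_1|^2\operatorname{Im}\tau$. Only one of these two types occurs, and the total change is zero. So each such factor fixes the vector on which it acts. The same eigenvalue then occurs for every $\tau$, and $f$ is constant.

Thus either $f$ is constant, or $f-2\cos\pi\theta$ has only real roots for every real $\theta$. Concavity follows from
$$\operatorname{arccosh}(|f|/2)=\int_0^1\log|f-2\cos\pi\theta|\,d\theta .\qquad∎$$

## 3. Proof of Theorem 4(1)

Let $c(\lambda)$ be a critical point of $\Delta_\gamma(\cdot,\lambda)$. It is analytic in $\lambda$. Put
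$$M(\lambda)=|\Delta_\gamma(c(\lambda),\lambda)|,\qquad P=(c,c-\lambda,2).$$

**Monotonicity.** Suppose $M'(\lambda)=0$ for some $\lambda>0$. Then both partial derivatives of $\Delta_\gamma$ vanish, so $dt_\gamma$ is a multiple of $dz=dt_\infty$ at $P$. This contradicts Lemma 6(a) with $e=\gamma$ and $r=\infty$, because $t_\infty(P)=2$. Since $M\ge2=M(0)$, it follows that $M'>0$ and $M>2$ for all $\lambda>0$.

**The lower bound.** Near $P$ put $\ell=\operatorname{arccosh}(|t_\gamma|/2)$. Then $\ell(P)=qh_k$, and we write $\dot\ell=q\,\partial_\lambda h_k>0$. On the plane $z=2$ we have $\sqrt I=x-y$ near $P$. Hence, for some real $\kappa$,
$$d\ell=\dot\ell\,d\sqrt I+\kappa\,dz\quad\text{at }P .$$

Let $e$ be any slope with $|t_e(P)|<\Lambda$. Some convex combination of the associated vectors $X_\pm$ is annihilated by $dz$. This is trivial for $e=\infty$, and otherwise follows from Lemma 6(b) with $r=\infty$. Therefore
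$$\dot\ell\le\max\{d\ell(X_+),d\ell(X_-)\}.\tag{2}$$
If $M<\Lambda$ we could take $e=\gamma$, and (2) would give $\dot\ell\le0$. So $M\ge\Lambda$, which is the inequality $\sinh(qh_k)\ge\lambda/2$.

**The upper bound.** Put $T=\sqrt{4+\lambda^2/2}$. Among the slopes with $|t_e(P)|\le T$, which include $\infty$ but not $\gamma$, choose one that minimizes $i(e,\gamma)$.

There are neighbors $a,b$ with $a-b=e$ and $\gamma=ma+nb$, where $m\ge1$ and $n\ge0$. To see this, move $e$ to $\infty$ and take the consecutive integers enclosing $\gamma$. Then
$$i(e,\gamma)=m+n,\qquad i(a,\gamma)=n,\qquad i(b,\gamma)=m .$$
Use the coordinates $(u,v,w)=(t_a,t_b,t_e)$. By minimality $|u|>T$, and either $\gamma=a$ or also $|v|>T$.

We have $Q\ge\lambda^2/2\ge w^2-4$, so
$$(2v-uw)^2=4Q+(w^2-4)u^2\le2Qu^2 .$$
Hence $|du(X_\pm)|\le4|u|/\lambda$. The same bound holds for $v$ if $|v|>T$.

Put $\tau_0=\frac\lambda4(1-\sqrt{2/T})=1/C(\lambda)$. At the points $P+\tau X_\pm$ with $|\tau|\le\tau_0$ we have $|w|\le T$ and $|u|>\sqrt{2T}>2$. Unless $\gamma=a$, we also have $|v|>\sqrt{2T}$. So $|t_\gamma|>2$ at these points, by Lemma 5(b).

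By Lemma 6(c), $\ell$ is positive and concave on both segments. Thus $d\ell(X_\pm)\le\ell(P)/\tau_0$, and (2) gives $\dot\ell\le C(\lambda)\ell(P)$.

**Bands.** A band edge moves with velocity $F=-\partial_\lambda\Delta_\gamma/\partial_E\Delta_\gamma$. Expanding in partial fractions over the critical points $c_j$ gives
$$F(E)=\text{const}+\sum_j\frac{w_j}{E-c_j},\qquad w_j=-\frac{\partial_\lambda\Delta_\gamma(c_j)}{\partial_E^2\Delta_\gamma(c_j)} .$$
Each $w_j$ is positive because $M'>0$. So $F$ is strictly decreasing on each band, and the band shrinks. ∎

## 4. Proof of Theorem 4(2) and 4(3)

Let $a=p'/q'$ and $b=p''/q''$ be the Farey parents of $\gamma$, with $q'+q''=q$ and $pq'-p'q=1$. In this section $(u,v,t)=(t_a,t_b,t_\gamma)$.

### Small coupling

At zero potential, the derivative of a discriminant with respect to the potential at a site is the same for all sites. So for every rational $r$,
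$$\Delta_r(E,\lambda)=\Delta_r(E-\lambda r,0)+O(\lambda^2).$$
Moreover $\Delta_{p/q}(2\cos\theta,0)=2\cos q\theta$.

Consider the $n$-th gap from the bottom. Its label satisfies $k\equiv nq'\pmod q$. Put
$$\theta_n=\pi(1-n/q),\qquad \sigma=\cos q\theta_n=\pm1,\qquad \varepsilon=\frac{\lambda}{2q\sin\theta_n}.$$
The critical point is $2\cos\theta_n+\lambda\gamma+O(\lambda^2)$. Since $\gamma-a=1/(qq')$ and $\gamma-b=-1/(qq'')$ as real numbers, at this point
$$u=2\cos(q'\theta_n-\varepsilon)+O(\lambda^2),\qquad \sigma v=u+O(\lambda^2).$$
The equation $I=\lambda^2$ reads
$$\lambda^2=(u-\sigma v)^2+(M_k-2)(M_k+2-\sigma uv).$$
It follows that
$$M_k-2=\frac{\lambda^2}{4\sin^2(\pi k/q+\varepsilon)}+O(\lambda^4).\tag{3}$$
The leading term is strictly decreasing in $|k|$. The labels $k$ and $-k$ have the same $\varepsilon>0$, so the term of order $\lambda^3$ favors the negative label. This proves part 2 for small $\lambda$.

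We also record that at $\lambda=0$ and $\theta=\theta_n$,
$$\partial_\theta(u-\sigma v)=-2q\sin q'\theta_n\ne0 .\tag{4}$$

### A strip containing all the gaps

Fix $\lambda>0$ and let $\mathcal R=S_\lambda\cap\{t\ge2\}$. With $s=u+v$ and $\eta=u-v$, the surface has equation
$$(t+2)\eta^2=4(\Lambda^2-t^2)+(t-2)s^2 .\tag{5}$$
For $t\ge2$, the right side is nonnegative exactly when $t\le\rho(s)$. Here $\rho$ is continuous, even, strictly increasing in $|s|$, and $\rho(0)=\Lambda$.

So the fiber of $\mathcal R$ over $s$ is an arc. It rises from $(t,\eta)=(2,-\lambda)$ to the *ridge* point $(\rho(s),0)$ and descends to $(2,\lambda)$. Hence $\mathcal R$ is a strip $\mathbb R\times[-1,1]$, bounded by the two lines $\{t=2,\ \eta=\pm\lambda\}$. We call $s\to+\infty$ its right end.

For a slope $e\neq\gamma$, the set $S_\lambda\cap\{t_e=\pm2\}$ consists of four disjoint lines, permuted simply transitively by the sign changes. An *$e$-arc* is a bounded component of the intersection of these lines with $\mathcal R$.

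If $g(e)=\infty$, then $t=\Delta_{g(\gamma)}(E,\lambda)$ on one of the four lines. Thus each gap at frequency $g(\gamma)$ gives exactly two $e$-arcs, exchanged by $(s,\eta)\mapsto(-s,-\eta)$. The maximum of $t$ on either arc is the critical value $M$ of that gap. We call it the *peak* of the arc. The $\infty$-arcs represent the gaps at frequency $\gamma$, and the $0$-arcs represent those at frequency $1/\gamma$.

**Every arc joins the two boundary lines.** By a change of Farey coordinates it suffices to treat $e=\infty$. At the two edges of a gap we have $u-\sigma v=\pm\lambda$. By (4), the two values are different for small $\lambda$. By continuity they are different for all $\lambda>0$, which proves the claim. In particular, disjoint arcs are ordered from left to right.

The unique point where an arc attains its peak has $s\neq0$. Otherwise $t\geq\Lambda$ and (5) would give $u=v=0$, contradicting Lemma 5(a). Call the arc *positive* or *negative* according to the sign of $s$ at that point. Each gap gives one arc of each sign.

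**Lemma 7.** Let $\Gamma$ be a positive arc. Let $\Gamma'$ be an arc, for any slope, that is disjoint from $\Gamma$ and lies to its right. Then $\Gamma'$ is positive and has a strictly larger peak.

*Proof.* From the peak point of $\Gamma$, go up the fiber to the ridge, and then follow the ridge to the right end. Along this path $t$ strictly increases. The path must cross $\Gamma'$, so $\Gamma'$ has a larger peak. If $\Gamma'$ were negative, the mirror argument would give the opposite inequality. ∎

The $q-1$ positive $\infty$-arcs are disjoint. So the numbers $M_k$ are distinct for every $\lambda>0$. By continuity their order does not depend on $\lambda$, and (3) proves **part 2**.

### Comparing $\gamma$ with $1/\gamma$

Let $\Gamma$ be the positive $\infty$-arc with label $k$. Parametrize one boundary line by $(u,v,t)=(E,E-\lambda,2)$, and let $E_*$ be the endpoint of $\Gamma$ on it. On this line $t_\infty$ and $t_0$ are themselves Kohmoto discriminants, of degrees $q$ and $p$.

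For $e=0,\infty$, let $Z_e$ count the zeros of $t_e$ in $(E_*,\infty)$, and let $n_e$ count the $e$-arcs ending there. By part 2 and Lemma 7,
$$n_\infty\in\{2|k|-2,\ 2|k|-1\}.$$
There are $2i(e,\gamma)-2$ disjoint $e$-arcs. Their endpoints on the line are therefore all but two of the $2i(e,\gamma)$ band edges of $t_e$. Each band contains one zero, so
$$|n_e-2Z_e|\le3 .$$

By Lemma 5(a), $t_0$ and $t_\infty$ have no common zero on the line for any $\lambda>0$. The relative order of their zeros is thus independent of $\lambda$, and it persists weakly at $\lambda=0$. At $\lambda=0$, the $j$-th zeros from the right are $2\cos(\pi(j-\frac12)/p)$ and $2\cos(\pi(j-\frac12)/q)$. Hence
$$\frac{Z_\infty-\frac12}{q}\le\frac{Z_0+\frac12}{p},\qquad \frac{Z_0-\frac12}{p}\le\frac{Z_\infty+\frac12}{q}.$$
(Each inequality is trivial if one of the zeros it compares does not exist.) So $|Z_0-\gamma Z_\infty|\le1$, and therefore $|n_0-\gamma n_\infty|\le8$.

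On $\Gamma$ the function $t_0$ is affine and nonconstant, so at most two $0$-arcs meet $\Gamma$. By Lemma 7, any other $0$-arc lies to the right of $\Gamma$ if and only if it is positive and has a larger peak.

Let $R$ be the number of labels $m$ with $M_m(1/\gamma)>M_k(\gamma)$. We have shown that $|R-n_0|\le2$, so
$$2\gamma|k|-12\le R\le2\gamma|k|+10 .$$
By part 2, the label $m$ has rank $2|m|-1$ or $2|m|$. Finally, $M_m(1/\gamma)=2\cosh(p\,h_m(1/\gamma))$ and $M_k(\gamma)=2\cosh(q\,h_k(\gamma))$. This proves **part 3**. ∎

## 5. Combs and dimension

The function $L$ is nonnegative, upper semicontinuous, zero on $\Sigma$ and harmonic elsewhere. It is therefore continuous, and it is the Green function of $\mathbb C\setminus\Sigma$.

We use the Akhiezer–Levin and Marchenko–Ostrovskii representation; see [EY]. The function
$$\Theta(z)=1+\frac i\pi\int\log(z-E)\,d\nu(E)$$
maps the upper half-plane $\mathbb H$ conformally onto the *comb domain*
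$$\Omega=\{\xi+iy:\ 0<\xi<1,\ y>\Pi(\xi)\}.$$
Here $\Pi(\{k\alpha\})=h_k/\pi$, and $\Pi=0$ elsewhere. We call the slits *teeth*.

The map $\Theta$ extends continuously to $\mathbb R$ as $N+iL/\pi$, and it tends to infinity at infinity. Consequently $\Theta^{-1}$ extends continuously to every $\xi\in(0,1)$ with $\Pi(\xi)=0$.

If $\alpha_n\to\alpha$, then $\Theta_n\to\Theta$ locally uniformly. Carathéodory's kernel theorem gives:

> **(K)** Every compact subset of $\Omega$ lies in $\Omega_n$ for large $n$. Every boundary point of $\Omega$ is a limit of boundary points of $\Omega_n$.

**Lemma 8.** If rationals $\gamma_n$ converge to an irrational $\alpha\in(0,1)$, then $h_k(\gamma_n,\lambda)\to h_k(\alpha,\lambda)$.

*Proof.* The first half of (K) gives $\limsup h_k(\gamma_n)\le h_k(\alpha)$ for every $k$.

Suppose $h_k(\alpha)>0$. Apply the second half of (K) to the tip of this tooth. It gives labels $k_n$ with $\{k_n\gamma_n\}\to\{k\alpha\}$ and $\liminf h_{k_n}(\gamma_n)\ge h_k(\alpha)$.

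By continuity of $L$, we have $h_j(\alpha)\to0$ as $|j|\to\infty$. Choose $j$ with $h_j(\alpha)<h_k(\alpha)$. For large $n$ we get $h_{k_n}(\gamma_n)>h_j(\gamma_n)$, so $|k_n|\le|j|$ by Theorem 4(2). Since $\alpha$ is irrational, $k_n=k$ eventually. ∎

Thus Theorem 4(3), and Theorem 4(2) with weak inequalities, hold at irrational frequencies. Integrating Theorem 4(1) and passing to the limit also gives
$$h_k(\alpha,\lambda)\le h_k(\alpha,\lambda')\le K(\lambda,\lambda')\,h_k(\alpha,\lambda)\qquad(0<\lambda<\lambda').\tag{6}$$

For $Z\subset\mathbb R$ define
$$\delta_{\alpha,\lambda}(Z)=\dim\{E\in\Sigma_{\alpha,\lambda}:N(E)\in Z+\mathbb Z\}.$$
The map $N$ sends $\nu$ to Lebesgue measure on $[0,1]$, and it is injective on $\Sigma$ outside a countable set. Hence
$$D=\delta(\mathbb R),\qquad d=\inf\{\delta(Z):\mathbb R\setminus Z\text{ is Lebesgue null}\}.\tag{7}$$

Extend $\Pi_{\alpha,\lambda}$ periodically to $\mathbb R\setminus\mathbb Z$. A *scaled comb* is a pair
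$$\Pi(\xi)=\kappa\,\Pi_{\alpha,\lambda}(\xi/\kappa),\qquad\delta(Z)=\delta_{\alpha,\lambda}(Z/\kappa),\qquad\kappa>0 .$$
Its *walls* are the points of $\kappa\mathbb Z$. For $\lambda=0$ we get the *free comb*, with $\Pi=0$ and $\delta(Z)=\dim Z$.

We need the following published result.

**Hamilton's theorem [H].** If $g$ maps the unit disc conformally into itself and $F$ is a subset of the unit circle, then $\dim g^{-1}(F)\le\dim F$. Here $g^{-1}(F)$ is the set of boundary points at which $g$ has a radial limit in $F$.

In the next two lemmas, $(\Pi,\delta)$ and $(\Pi',\delta')$ are scaled combs, $J$ is an open interval containing no wall of either, and $K\ge1$.

**Lemma 9.** Let $f:\mathbb R\to[0,\infty)$ be $\varepsilon$-Lipschitz. Suppose $\Pi\le K\Pi'+f$ at all but finitely many points of $J$. Then
$$\delta'(Z)\le K(1+\varepsilon)^2\,\delta(Z)\qquad\text{for all }Z\subset J\cap\{f=0\}.$$

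*Proof.* Discarding a countable set, we may assume $\Pi=\Pi'=0$ on $Z$. Let $\Phi,\Phi'$ be the scaled and translated comb maps whose bases contain $J$. Put $Y=\Phi'^{-1}(Z)$ and $K'=K(1+\varepsilon)^2$. The map
$$G(x+iy)=x+i(Ky+f(x))$$
is a $K'$-quasiconformal homeomorphism of the plane that fixes $Z$ pointwise.

Let $B\subset\mathbb H$ be a small half-disc centered at a point of $Y$. Then $\operatorname{Re}\Phi'(B)$ lies in $J$ and avoids the exceptional points, so $G(\Phi'(B))\subset\Phi(\mathbb H)$. Therefore
$$\psi=\Phi^{-1}\circ G\circ\Phi':B\to\mathbb H$$
is a $K'$-quasiconformal embedding. Let $Y_B$ be the part of $Y$ on the open diameter of $B$. At each point of $Y_B$, the map $\psi$ has a limit in $\Phi^{-1}(Z)\subset\mathbb R$.

Write $\psi=g\circ\phi$, where $g$ is a Riemann map from the disc onto $\psi(B)$. Then $\phi$ maps $B$ quasiconformally onto the disc. It extends homeomorphically to the boundary, and by reflection it extends $K'$-quasiconformally across the diameter. Its inverse is therefore locally $1/K'$-Hölder there. Together with Hamilton's theorem, this gives
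$$\dim Y_B\le K'\dim\phi(Y_B)\le K'\dim\Phi^{-1}(Z)=K'\delta(Z).$$
Countably many sets $Y_B$ cover $Y$. ∎

Comparing with the free comb shows that every scaled comb satisfies $\delta'(Z)\le\dim Z$.

**Lemma 10.** Let $X=\{\xi\in J:\Pi(\xi)>K\Pi'(\xi)\}$. Suppose $\sum_{\xi\in X}\Pi(\xi)^s<\infty$ for every $s>0$. Then $\delta'(Z)\le K\delta(Z)$ for all $Z\subset J$.

*Proof.* If $X$ is finite, use Lemma 9 with $f=0$. Otherwise enumerate $X$ as $\xi_1,\xi_2,\dots$ and put
$$f_n(x)=\sup_{j\ge n}\bigl(\Pi(\xi_j)-\varepsilon|x-\xi_j|\bigr)_+ .$$
Lemma 9 applies to each set $Z\cap\{f_n=0\}$. Every remaining point of $Z$ lies in infinitely many of the intervals $|x-\xi_j|<\Pi(\xi_j)/\varepsilon$. These points form a set of dimension zero, so $\delta'$ vanishes on it. Now let $\varepsilon\to0$. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** Apply Lemma 9 with $f=0$ to both inequalities in (6). For every $Z\subset\mathbb R$ this gives
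$$\delta_{\alpha,\lambda'}(Z)\le\delta_{\alpha,\lambda}(Z)\le K(\lambda,\lambda')\,\delta_{\alpha,\lambda'}(Z).$$
Now use (7). In the Fibonacci case, $D$ and $d$ are analytic and nonconstant, so they are strictly decreasing. ∎

Theorem 1 follows from an exact self-similarity.

**Proposition 11.** For irrational $\alpha\in(0,1)$, $\lambda>0$ and every $Z\subset\mathbb R$,
$$\delta_{\alpha,\lambda}(Z)=\delta_{1/\alpha,\lambda}(Z/\alpha).$$

*Proof.* Let $\Pi$ be the comb of $\alpha$, and let $\Pi'$ be the comb of $1/\alpha$ scaled by $\alpha$. It suffices to treat $Z$ contained in a component $J$ of $\mathbb R\setminus(\mathbb Z\cup\alpha\mathbb Z)$. Over $J$, both combs have their teeth at the points $\xi=k\alpha+m$, and
$$\pi\Pi(\xi)=h_k(\alpha),\qquad\pi\Pi'(\xi)=\alpha\,h_m(1/\alpha).$$
In $J$, each $k$ and each $m$ occurs at most once, and $|m|-\alpha|k|$ is bounded. By Theorem 4(3), there is a positive integer $b$ such that
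$$\pi\Pi'(\xi)\ge h_{|k|+b}(\alpha),\qquad \pi\Pi(\xi)\ge\alpha\,h_{|m|+b}(1/\alpha).\tag{8}$$

Fix $K>1$. If $\Pi(\xi)>K\Pi'(\xi)$, then $h_k>Kh_{|k|+b}$ at frequency $\alpha$. Divide these labels $k$ into finitely many classes according to their sign and their residue modulo $b+1$. If $k,k'$ lie in the same class and $|k'|>|k|$, the ordering of the heights gives
$$h_{k'}\le h_{|k|+b}<h_k/K .$$
So the heights decay geometrically in each class, and Lemma 10 gives $\delta'(Z)\le K\delta(Z)$.

The second inequality in (8) gives $\delta(Z)\le K\delta'(Z)$ in the same way. Let $K\to1$. ∎

**Proof of Theorem 1.** By (7) and Proposition 11, $D$ and $d$ are invariant under the Gauss map $\alpha\mapsto\{1/\alpha\}$. So they depend only on $\lambda$ and the tail.

Both are Borel functions of $\alpha$, because $\nu$ is weakly continuous in $\alpha$. For $D$, the support of $\nu$ is then a Borel function of $\alpha$, and Hausdorff dimension is a Borel function on compact sets [MM]. For $d$, use its description as the $\nu$-essential supremum of the lower local dimension.

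The Gauss map is ergodic for a measure equivalent to Lebesgue measure. Hence, on one set of full measure, $D$ and $d$ are independent of $\alpha$ for every rational $\lambda>0$. The continuity in Theorem 2 extends this to all $\lambda>0$. ∎

## 7. Proof of Theorem 3

### Part 1

We first show that there is an absolute constant $C_1$ such that
$$|k|\,h_k(\alpha,\lambda)\le C_1\sqrt\lambda\qquad(0<\lambda\le1).\tag{9}$$

The norm $(\xi_1^2-2\xi_1\xi_2\cos\theta+\xi_2^2)^{1/2}$ is preserved by the free transfer matrix at energy $2\cos\theta$. In this norm, $e_{12}$ has norm at most $1/\sin\theta$. Hence, for $0<\theta<\pi$,
$$L(E)\le\frac{\operatorname{mean}_n|E-\lambda v_n-2\cos\theta|}{\sin\theta}.$$
This has two consequences.

(i) All bounded gaps lie in $[-2,2+\lambda]$. Take $2\cos\theta$ to be the point of $[-2+\lambda,2-\lambda]$ nearest to $E$. This gives $h_k\le4\sqrt\lambda$ for every $k$.

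(ii) Let $k\ge1$ and $(k+1)\alpha\le\frac12$. The potential is nonnegative and supported on a set of density $\alpha$. So in gap $k$, the free integrated density of states lies in $[k\alpha,(k+1)\alpha]$. Thus $E=2\cos\theta$ with $\sin\theta\ge2k\alpha$, and $h_k\le\lambda/(2k)$.

These estimates give (9) for $1\le k\le7/\alpha$. If $\alpha>1/8$, use (i). If $\alpha\le1/8$, use (ii) up to $\bar k=\lfloor1/(2\alpha)\rfloor-1\ge1/(4\alpha)$, and use $h_k\le h_{\bar k}\le2\alpha\lambda$ beyond it.

If $k>7/\alpha$, put $k_1=\lfloor\alpha k-6\rfloor\ge1$ and $\alpha_1=\{1/\alpha\}$. Theorem 4(3) gives
$$k\,h_k(\alpha)\le(1+7/k_1)\,k_1h_{k_1}(\alpha_1).$$
Iterate until $k_j\le7/\alpha_j$. Since $\alpha_j\alpha_{j+1}<\frac12$, we have $k_{j+2}\le k_j/2$. So the process stops, and $\sum1/k_j\le4$. The product of the factors is at most $e^{28}$. This proves (9) for $k>0$. For $k<0$ it follows from the ordering and (i).

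For $c>0$ let
$$B_c=\{x\in(0,1):|k|\operatorname{dist}(x-k\alpha,\mathbb Z)\ge c\text{ for all }k\ne0\}.$$
By [BHKV], the set $\bigcup_{c>0}B_c$ has dimension $1$ for every $\alpha$.

By (9), the function $f(x)=\sup_{0<\xi<1}(\Pi(\xi)-\varepsilon|x-\xi|)_+$ vanishes on $B_c$ as soon as $C_1\sqrt\lambda\le\varepsilon c$. Lemma 9, with $\Pi'$ the free comb, then gives
$$\dim B_c\le(1+\varepsilon)^2D(\alpha,\lambda).$$
Let $\lambda\to0$, and then let $\varepsilon,c\to0$. ∎

### Part 2

Positivity, and the equality $D=1$ when $K_*=\infty$, follow from the large coupling results [LW, LQW] and Theorem 2.

Suppose now that $K_*<\infty$. Then there is $R$ such that $q_n\le e^{Rn}$ for infinitely many $n$, and we consider only these $n$. Call $m$ *good* if $a_{m+1},\dots,a_{m+20}\le A$. At most $Rn/\log A$ of the first $n$ digits exceed $A$. So we can fix $A$ such that, for large $n$, there are at least $n/4$ good indices $m\le n-21$ of the same parity.

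**Step 1: a uniform lower bound for one height.** Let $\mathcal C$ be the closure of the set of numbers whose first twenty digits are at most $A$. Every rational in $\mathcal C$ has denominator at least $2^{10}$. So every frequency in $\mathcal C$ has more than $58$ open bounded gaps.

We claim that $h_{29}\ge2c$ on the rationals of $\mathcal C$, for some $c=c(A,\lambda)\in(0,1)$. Otherwise $h_{29}\to0$ along a convergent sequence of rationals in $\mathcal C$. By (K) and Theorem 4(2), the limit comb would have at most $58$ teeth, a contradiction.

**Step 2: tall teeth at every good scale.** Let $\gamma=p_n/q_n$, and let $m\le n-20$ be good. Put $\gamma_j=[0;a_{j+1},\dots,a_n]$ and $\beta_j=\gamma_0\cdots\gamma_{j-1}$. Then $\gamma_j$ has denominator $\beta_jq_n$, and $\frac12\le\beta_mq_m\le1$.

Define $k_0=q_m$ and $k_{j+1}=\lceil\gamma_jk_j+6\rceil$. Since $\gamma_j\gamma_{j+1}\le\frac12$, for $j\le m$ we have
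$$k_j\le\beta_jq_m+28\le57\beta_jq_m<\beta_jq_n/2 .$$
So $k_j$ is a label for $\gamma_j$, and $k_m\le29$. Parts 2 and 3 of Theorem 4 give
$$h_k(\gamma)\ge\beta_m\,h_{29}(\gamma_m)\ge c/q_m\qquad(1\le k\le q_m).$$
Every real number lies within $2/q_m$ of the foot $k\gamma$ of one of these teeth, modulo $1$.

**Step 3: the measure of the approximants.** Start planar Brownian motion at $\Theta_\gamma(ie^\pi)$, whose imaginary part is at least $1$. Put $y_m=c/(2\pi q_m)$. By Step 2 and scaling, there is $\eta=\eta(c)>0$ with the following property. For each good $m$, after first reaching height $y_m$, the motion leaves the comb domain before reaching height $y_m/2$ with probability at least $\eta$.

Since $y_{m+2}\le y_m/2$, the strong Markov property shows that the motion exits through the base with probability at most $(1-\eta)^{n/4}$. By conformal invariance, this probability is the harmonic measure of $\Sigma_{\gamma,\lambda}\subset[-2,2+\lambda]$ in $\mathbb H$, seen from $ie^\pi$. Hence
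$$|\Sigma_{p_n/q_n,\lambda}|\le C_2(\lambda)\,(1-\eta)^{n/4}.$$
The same argument gives the same bound for $p_{n-1}/q_{n-1}$.

By (1), the spectrum $\Sigma_{\alpha,\lambda}$ is covered by the at most $2q_n$ bands $B$ of these two approximants. For $0<s<1$, Hölder's inequality gives
$$\sum_B|B|^s\le(2e^{Rn})^{1-s}\bigl(2C_2(1-\eta)^{n/4}\bigr)^s .$$
This tends to zero if $s$ is close enough to $1$. Therefore $D(\alpha,\lambda)<1$. ∎

## References

[BB] R. Band, S. Beckus, *From quasiperiodicity to a complete coloring of the Kohmoto butterfly*, arXiv:2509.24025.

[BBL] R. Band, S. Beckus, R. Loewy, *The Dry Ten Martini Problem for Sturmian Hamiltonians*, arXiv:2402.16703.

[BBG] J. Bellissard, A. Bovier, J.-M. Ghez, *Gap labelling theorems for one-dimensional discrete Schrödinger operators*, Rev. Math. Phys. 4 (1992).

[BIST] J. Bellissard, B. Iochum, E. Scoppola, D. Testard, *Spectral properties of one-dimensional quasi-crystals*, Comm. Math. Phys. 125 (1989).

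[Bo] B. Bowditch, *Markoff triples and quasifuchsian groups*, Proc. London Math. Soc. 77 (1998).

[BHKV] Y. Bugeaud, S. Harrap, S. Kristensen, S. Velani, *On shrinking targets for $\mathbb Z^m$ actions on tori*, Mathematika 56 (2010).

[C] S. Cantat, *Bers and Hénon, Painlevé and Schrödinger*, Duke Math. J. 149 (2009).

[CQ] J. Cao, Y. Qu, *Almost sure dimensional properties for the spectrum and the density of states of Sturmian Hamiltonians*, arXiv:2310.07305.

[DEG] D. Damanik, M. Embree, A. Gorodetski, *Spectral properties of Schrödinger operators arising in the study of quasicrystals*, arXiv:1210.5753.

[DG] D. Damanik, A. Gorodetski, *Almost sure frequency independence of the dimension of the spectrum of Sturmian Hamiltonians*, Comm. Math. Phys. 337 (2015).

[DGY] D. Damanik, A. Gorodetski, W. Yessen, *The Fibonacci Hamiltonian*, Invent. Math. 206 (2016).

[EY] A. Eremenko, P. Yuditskii, *Comb functions*, Contemp. Math. 578 (2012).

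[G] W. Goldman, *The modular group action on real SL(2)-characters of a one-holed torus*, Geom. Topol. 7 (2003).

[H] D. H. Hamilton, *Conformal distortion of boundary sets*, Trans. Amer. Math. Soc. 308 (1988), 69–81.

[LQW] Q.-H. Liu, Y.-H. Qu, Z.-Y. Wen, *The fractal dimensions of the spectrum of Sturm Hamiltonian*, Adv. Math. 257 (2014).

[LW] Q.-H. Liu, Z.-Y. Wen, *Hausdorff dimension of spectrum of one-dimensional Schrödinger operator with Sturmian potentials*, Potential Anal. 20 (2004).

[Lu] A. Luna, *On the spectrum of Sturmian Hamiltonians of bounded type in a small coupling regime*, arXiv:2408.01637.

[MM] P. Mattila, R. D. Mauldin, *Measure and dimension functions: measurability and densities*, Math. Proc. Cambridge Philos. Soc. 121 (1997).

[Y] W. Yessen, *Spectral analysis of tridiagonal Fibonacci Hamiltonians*, arXiv:1111.0953.
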